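\documentclass[10pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\def\A{\mathbb A}\def\C{\mathbb C}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\GL{\mathrm{GL}}\def\U{\mathrm U}\def\Nm{\mathrm N}
\def\Aut{\operatorname{Aut}}\def\Hom{\operatorname{Hom}}\def\Tr{\operatorname{Tr}}
\def\CR{\operatorname{cr}}\def\ic{\operatorname{ic}}
\def\cD{\mathcal D}\def\cP{\mathcal P}\def\cL{\mathcal L}\def\cK{\mathcal K}\def\cH{\mathcal H}
\def\fa{\mathfrak a}\def\sA{\mathsf A}\def\sB{\mathsf B}
\def\Kg{K^{\rm gal}}\def\<{\langle}\def\>{\rangle}

\title{Square classes of central Rankin--Selberg $L$-values over CM fields}
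\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that cross ratios of central Rankin--Selberg $L$-values for $\GL_n\times\GL_m$ over a CM field are squares in the Hecke field, up to a product of local constants. At split places these constants are $\varepsilon$-factors. The representations are regular algebraic and conjugate self-dual, with compatible local signs. The difference $n-m$ is any odd integer, and the infinity types may be in any relative position, subject to a mild regularity condition. The main step is the Galois equivariance of Bessel periods on unitary groups of any signature. We obtain it by moving the periods to totally definite groups through a chain of theta lifts.
\end{abstract}

\maketitle

\section{Introduction}

Our goal is an automorphic counterpart of the fact that a finite Tate--Shafarevich group has essentially square order. Let $M$ be a pure motive of weight $-1$ with a symplectic polarization, and suppose that $L(M,0)\neq0$. The conjecture of Bloch and Kato \cite{BK} expresses the algebraic part of $L(M,0)$ through Tamagawa factors, the square of the order of a torsion group, and the order of a Tate--Shafarevich group. The last group carries a skew-symmetric pairing \cite{Fl}, so the algebraic part should be a square up to local factors. If $M$ is a tensor product, then by Yoshida \cite{Yo} its Deligne period is a period of the first factor times a period of the second. When each factor runs through two motives with the same Hodge numbers, the periods therefore cancel in the cross ratio
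\[
\CR(x_{ij})=\frac{x_{11}\,x_{22}}{x_{12}\,x_{21}}.
\]
The prediction then involves no motives: a cross ratio of central Rankin--Selberg values of symplectic type should be a square in the Hecke field, up to local factors.

Chen \cite{Ch1} conjectured that cross ratios of critical values lie in the Hecke field, and proved this over $\Q$ under regularity conditions. For CM fields, see the work of Grobner, Harris and Lin \cite{GHL}. These results do not determine the square class. Over function fields, Abdurrahman and Venkatesh \cite{AV} found a formula for the square class of the central value of an unramified symplectic $L$-function. They ask for an extension to number fields and to ramified representations, with local invariants refining the $\varepsilon$-factors \cite[\S1.3]{AV}.

Over number fields, square roots of central values are known to be rational when a period formula expresses them as finite sums, CM values or cup products. This is so for $\GL_2\times\GL_1$ by Waldspurger \cite{Wa} and Gross \cite{Gr}, and for triple products by Harris and Kudla \cite{HK}. For $\GL_n\times\GL_{n-1}$ with interlacing infinity types, the Ichino--Ikeda formula on definite unitary groups serves the same purpose, and some other positions lead to cup products in coherent cohomology \cite{Ha,GHL}. For general ranks and positions the square root is a Bessel period on an indefinite unitary group, for which we know no cohomological interpretation. This is the case treated here.

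\subsection{Main results}

Let $K$ be a CM field with maximal totally real subfield $F$ and Galois closure $\Kg\subset\C$. Let $n>m\geq1$ with $n-m=2r+1$ odd. Let $\Pi$ and $\Sigma$ be regular algebraic conjugate self-dual cuspidal automorphic representations of $\GL_n(\A_K)$ and $\GL_m(\A_K)$. The parity condition says that $s=\frac12$ is critical for $L(s,\Pi\times\Sigma)$. At a real place $v$ of $F$, write the parameters of $\Pi_v$ and $\Sigma_v$ as
\[
\bigoplus_{a\in\sA_v}(z/\bar z)^{a},\qquad\bigoplus_{b\in\sB_v}(z/\bar z)^{-b},\qquad \sA_v\subset\tfrac{n-1}2+\Z,\quad\sB_v\subset\tfrac{m-1}2+\Z.
\]
Our regularity condition is that one of the pairs $(g_\sA,g_\sB)=(2,3)$ or $(3,2)$ has the following property at all $v$:
\begin{equation}\label{E:reg}
\begin{gathered}
\text{neighbours in $\sA_v\cup\sB_v$ that both lie in $\sA_v$ differ by at least $g_\sA$,}\\
\text{and neighbours that both lie in $\sB_v$ differ by at least $g_\sB$.}
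\end{gathered}
\end{equation}

Consider hermitian spaces $W_v\subset V_v$ of dimensions $m$ and $n$, where $V_v$ is the sum of $W_v$, a line of norm $1$ and $r$ hyperbolic planes. By the local Gan--Gross--Prasad conjecture \cite{GGP,BP}, there is exactly one triple $(W_v,\pi_v,\sigma_v)$, with $\pi_v$ and $\sigma_v$ in the $L$-packets of $\U(V_v)$ and $\U(W_v)$ attached to $\Pi_v$ and $\Sigma_v$, such that $\pi_v\otimes\sigma_v$ has a non-zero Bessel functional. We call a quadruple $(\Pi_1,\Pi_2;\Sigma_1,\Sigma_2)$ \emph{coherent} at $v$ if, in the triple attached to $(\Pi_{i,v},\Sigma_{j,v})$, the space $W_v$ is independent of $(i,j)$, $\pi_v$ depends only on $i$, and $\sigma_v$ depends only on $j$. This is automatic if $v$ splits in $K$, if $\Pi_{1,v}\cong\Pi_{2,v}$ and $\Sigma_{1,v}\cong\Sigma_{2,v}$, and in case (3) below.

\begin{thm}[Theorem \ref{T:main}]\label{T:A}
Let $\Pi_1,\Pi_2$ and $\Sigma_1,\Sigma_2$ be as above, with $\Pi_{1,\infty}\cong\Pi_{2,\infty}$ and $\Sigma_{1,\infty}\cong\Sigma_{2,\infty}$. Assume \eqref{E:reg}, that the quadruple is coherent at every finite place, and that the four central values are non-zero. Let $E\subset\C$ be a number field containing $\Kg$ and the four rationality fields. Then
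\[
\frac{L(\frac12,\Pi_1\times\Sigma_1)\,L(\frac12,\Pi_2\times\Sigma_2)}{L(\frac12,\Pi_1\times\Sigma_2)\,L(\frac12,\Pi_2\times\Sigma_1)}\ \in\ \prod_{v\nmid\infty}c_v\cdot E^{\times2}.
\]
The class $c_v\in\C^\times/E^{\times2}$ depends only on the local components at $v$, and has the following values.
\begin{enumerate}
\item If $v=w\bar w$ splits in $K$, then $c_v=\CR\varepsilon(\frac12,\Pi_{i,w}\times\Sigma_{j,w},\psi_v)$.
\item If $\Pi_{1,v}\cong\Pi_{2,v}$ or $\Sigma_{1,v}\cong\Sigma_{2,v}$, then $c_v=1$.
\item If $v\nmid2$ is inert and the four representations are unramified at $v$, then $c_v=1$.
\end{enumerate}
\end{thm}

\begin{rmk}
Condition \eqref{E:reg} allows every relative position of $\sA_v$ and $\sB_v$, and is empty when they interlace. It holds for base changes of symmetric powers of newforms of weight at least $4$. We do not treat, for example, a general position with $\Pi$ of trivial coefficient system. Nor do we compute $c_v$ outside cases (1)--(3).
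\end{rmk}

\begin{rmk}
Without coherence one does not expect constants that are local in this sense. Tamagawa numbers such as the valuation of the discriminant of a Tate curve should then appear, and these are not determined by the local representation.
\end{rmk}

\begin{rmk}
We use the endoscopic classification of unitary groups for cuspidal parameters \cite{Mok,KMSW,CZ}, and so inherit its reliance on the twisted weighted fundamental lemma.
\end{rmk}

Theorem \ref{T:A} has a consequence for a single pair $(\Pi,\Sigma)$, with no assumption on its ramification. Choose one place $w$ above each split finite place $v$, and put
\[
L^\natural(\Pi,\Sigma)=L(\tfrac12,\Pi\times\Sigma)\cdot\prod_w\varepsilon(\tfrac12,\Pi_w\times\Sigma_w,\psi_v)^{-1}.
\]

\begin{corollary}[Corollary \ref{C:twist}]\label{C:A}
Let $(\Pi,\Sigma)$ satisfy \eqref{E:reg}, and let $E$ be the compositum of $\Kg$ and the two rationality fields. Let $\chi$ be a character of $\A_K^\times/K^\times\A_F^\times$ of odd order $q$, ramified only at split places, with $E\cap\Q(\mu_q)=\Q$. Suppose that both terms of
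\[
x=L^\natural(\Pi,\Sigma\otimes\chi)/L^\natural(\Pi,\Sigma)
\]
are non-zero. Then some odd power of $x$ lies in $E(\mu_q)^{\times2}$. In particular $x$ is algebraic, and is a square in the field it generates over $E(\mu_q)$.
\end{corollary}

The square roots in Theorem \ref{T:A} come from the next result, whose notation is explained in \S\ref{SS:Bessel}. Its point is that $\alpha_i$ does not depend on $j$ and $\beta_j$ does not depend on $i$.

\begin{thm}[Theorem \ref{T:periods}]\label{T:B}
Let $(\pi_i)$ and $(\sigma_j)$ be finite families of cuspidal representations of $\U(V)$ and $\U(W)$ with cuspidal regular algebraic base changes. Assume that $\pi_{i,\infty}$ and $\sigma_{j,\infty}$ are independent of $i$ and $j$ and satisfy \eqref{E:reg}. Let $\tau\in\Aut(\C/\Kg)$. Let $\cP_{ij}$ and $\cP_{ij}^\tau$ be the finite parts of the Bessel periods on $\pi_i\otimes\sigma_j$ and on its $\tau$-conjugate. Then there are $\tau$-linear isomorphisms $\alpha_i:\pi_{i,f}\to{}^\tau\pi_{i,f}$ and $\beta_j:\sigma_{j,f}\to{}^\tau\sigma_{j,f}$ such that
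\[
\tau\big(\cP_{ij}(x\otimes y)\big)=\cP^\tau_{ij}\big(t_\tau^{-1}\alpha_ix\otimes\beta_jy\big)\quad\text{for all }i,j,
\]
where $t_\tau$ is an explicit diagonal element.
\end{thm}

The theta correspondence converts a Bessel period into a Fourier--Jacobi period and conversely. This goes back to Furusawa \cite{Fu} and others; general forms are due to Gomez and Zhu \cite{GZ} locally and to Wang \cite{Wang} globally. Successive seesaws were used in the local branching problem by Gan and Ichino \cite{GI} and by Xue \cite{Xue}. We use the conversion to insert Hecke characters into the two parameters until the infinity types interlace. The groups are then totally definite and the period is a finite sum. We never ask whether a theta lift is rational. It changes the period by a constant depending on $\pi_i$ times a constant depending on $\sigma_j$, and such constants can be absorbed into $\alpha_i$ and $\beta_j$. By allowing non-tempered lifts, we need the non-vanishing of $L$-values only at points $s\geq1$.

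In \S\ref{S:theta} we collect the facts on theta lifts. In \S\ref{S:periods} we show that Galois equivariance of periods is unchanged by theta lifting (Proposition \ref{P:invariance}). In \S\ref{S:main} we construct the chain of lifts, compute the local constants and prove the two theorems. Anticyclotomic twists are treated in \S\ref{S:twists}.

\subsection{Notation}

Write $\A=\A_F$, let $\A_f$ be its finite part, and put $[G]=G(F)\backslash G(\A)$. Let $\Tr$, $\Nm$ and $\eta$ be the trace, norm and quadratic character of $K/F$. Fix $\delta\in K^\times$ of trace zero, and $K_v\cong\C$ for each real $v$. Let $\psi$ be the standard character of $\A_\Q/\Q$ composed with $\Tr_{F/\Q}$. Hermitian forms are non-degenerate and linear in the first variable. Automorphic representations are spaces of smooth forms, and archimedean tensor products are completed. For a smooth representation $\pi$ and $\tau\in\Aut(\C)$, put ${}^\tau\pi=\pi\otimes_{\C,\tau}\C$.

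The character $(z/\bar z)^x$ of $\C^\times$ has \emph{exponent} $x$. The infinitesimal character of a discrete series representation $\pi$ of $\U(p,q)$ is viewed as a subset $\ic(\pi)$ of $\frac{p+q-1}2+\Z$. Finally,
\[
\rho_k=\{\tfrac{k-1}2,\tfrac{k-3}2,\dots,\tfrac{1-k}2\}.
\]

\section{Theta lifts for unitary groups}\label{S:theta}

This section fixes conventions and provides the lifts used later.

\subsection{Weil representations}

Let $V,V'$ be hermitian spaces, and give $V\otimes_KV'$ the symplectic form $\Tr(\delta\<\,,\>\<\,,\>)$. Let $\chi,\chi'$ be Hecke characters of $K$ restricting to $\eta^{\dim V'}$ and $\eta^{\dim V}$. They give splittings over $\U(V)$ and $\U(V')$ respectively \cite{HKS}. We obtain a Weil representation $\omega=\omega_{V,V'}$ of these groups and of the Heisenberg group, normalized as in \cite{GI,Ic}, with theta functional $\Theta$. It is multiplicative for orthogonal sums, and $\bar\omega$ is the Weil representation for $(V,-V',\chi^{-1},\chi'^{-1})$. For $\varphi\in\omega$ and a cusp form $f$ on $\U(V)$, put
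\[
\vartheta(\varphi,f)(g')=\int_{[\U(V)]}\Theta(\omega(g,g')\varphi)f(g)\,dg.
\]
There is no complex conjugation here. Accordingly, the local lift $\vartheta(\pi_v)$ is the irreducible representation $\pi_v'$ with $\Hom(\omega_v\otimes\pi_v,\pi_v')\neq0$, or zero if there is none. By Howe duality \cite{Ho,Mi,GT}, $\pi'_v$ is unique and this space has dimension one. We use the same notation in the opposite direction.

Suppose that $V=X\oplus V_0\oplus Y$, with $X,Y$ isotropic and with dual bases $x_1,\dots,x_r$ and $y_1,\dots,y_r$. Let $N_X$ be the unipotent radical of the stabilizer of $X$. An element $n\in N_X$ has coordinates $v_l\in V_0$, defined by $ny_l\equiv y_l+v_l \pmod X$. In the mixed model, $\omega$ consists of Schwartz functions of $z=\sum y_l\otimes z_l\in(Y\otimes V')(\A)$ with values in $\omega_{V_0,V'}$. For $a\in\GL(X)$, $g_0\in\U(V_0)$ and $n\in N_X$,
\begin{equation}\label{E:mixed}
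\begin{aligned}
\omega(ag_0,g')\varphi(z)&=\chi(\det a)|\det a|_K^{\dim V'/2}\,\omega_{V_0,V'}(g_0,g')\,\varphi((a,g')^{-1}z),\\
\omega(n)\varphi(z)&=\nu_z(n)\varphi(z).
\end{aligned}
\end{equation}
Here $\nu_z(n)$ is a Heisenberg operator lying over $-\sum v_l\otimes z_l$. The subgroup where all $v_l$ vanish is a space of hermitian matrices. It acts through the character obtained by pairing with the Gram matrix of $(z_1,\dots,z_r)$.

\subsection{Galois conjugation}\label{SS:conj}

Fix $\tau\in\Aut(\C/\Kg)$, and let $\kappa_\tau\in\widehat\Z^\times$ satisfy $\tau(\psi(x))=\psi(\kappa_\tau x)$ on $\A_f$. The restriction of $\eta$ to $\A_\Q^\times$ corresponds to $\det\operatorname{Ind}_F^\Q\eta/\det\operatorname{Ind}_F^\Q1$, which is trivial on $\tau$. So $\eta(\kappa_\tau)=1$, and we may fix a factorization
\[
\kappa_\tau=a_\tau\Nm(\zeta),\qquad a_\tau\in F^\times\text{ totally positive},\quad\zeta\in\A_{K,f}^\times.
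\]
Put $\psi^\tau=\psi(a_\tau\,\cdot)$. If $\chi$ restricts to $\eta^e$, then $\chi|\cdot|_K^{e/2}$ is algebraic. Define $\chi^\tau$ by requiring $\chi^\tau|\cdot|_K^{e/2}$ to be its $\tau$-conjugate. Since $\tau$ fixes $\Kg$, we have $\chi^\tau_\infty=\chi_\infty$. Let $\omega^\tau$ be the Weil representation for $(\psi^\tau,\chi^\tau,\chi'^\tau)$. As $a_\tau$ is totally positive, $\omega^\tau_\infty\cong\omega_\infty$ as representations of the unitary groups.

\begin{lemma}\label{L:J}
There is a $\tau$-linear isomorphism $J:\omega_f\to\omega^\tau_f$ that commutes with $\U(V)(\A_f)\times\U(V')(\A_f)$ and carries the action of a Heisenberg element $(w,s)$ to that of $(\zeta w,\Nm(\zeta)s)$. In the mixed model, $(J\varphi)(\zeta z)=J_0(\varphi(z))$, where $J_0$ is such an isomorphism for $\omega_{V_0,V'}$.
\end{lemma}

\begin{proof}
We have $\tau\circ\psi_f=\psi_f^\tau(\Nm(\zeta)\,\cdot)$. The Stone--von Neumann theorem gives $J$ with the second property, unique up to a scalar. Uniqueness gives the formula in the mixed model. Since $\zeta$ commutes with the unitary groups, $J$ intertwines their actions up to a character. By symmetry it suffices to show that this character is trivial on $\U(V)$. Replacing $V$ by $V\oplus(-V)$, we may assume that $V=X\oplus Y$. Then $J$ commutes with $\GL(X)$, by \eqref{E:mixed} and the definition of $\chi^\tau$. A character of $\U(V)(\A_f)$ that is trivial on $\GL(X)(\A_f)$ is trivial.
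\end{proof}

In particular, at finite places $\omega^\tau$ lifts ${}^\tau\pi_v$ to ${}^\tau\vartheta(\pi_v)$.

\subsection{Auxiliary lemmas}

The first lemma combines Li's description of theta lifts in the good range \cite{Li1} with Atobe's non-vanishing criterion \cite{At}. See \cite[Theorem 4.1]{Ic} for the formulas in our normalization.

\begin{lemma}\label{L:real}
Let $\pi$ be a discrete series representation of $\U(p,q)$, and let $k\geq1$. Let $\chi,\chi'$ have exponents $x\in\frac{p+q+k}2+\Z$ and $x'$. Assume that $x+\rho_k$ is disjoint from $-\ic(\pi)$. There is a pair $(p_0,q_0)$ with $p_0+q_0=p+q$ and the following property. If $p'+q'\in p+q+k-2\Z_{\geq0}$, then the lift of $\pi$ to $\U(p',q')$ is non-zero exactly when $p'\geq p_0$ and $q'\geq q_0$. If moreover $p'+q'=p+q+k$, the lift is cohomologically induced in the good range from $\U(1)^{p+q}\times\U(p'-p_0,q'-q_0)$. Its infinitesimal character is
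\[
\big((-\ic(\pi))\cup(x+\rho_k)\big)-x+x'.
\]
\end{lemma}

We call $(p'-p_0,q'-q_0)$ the \emph{excess}, and say that it is \emph{definite} if it is $(k,0)$ or $(0,k)$. In that case the lift is a discrete series representation, and all lower lifts in the Witt tower vanish.

\begin{definition}
An irreducible cuspidal representation of $\U(V)$ is \emph{$k$-admissible} if:
\begin{itemize}
\item it has multiplicity one in the cuspidal spectrum;
\item its archimedean components are discrete series representations;
\item its base change agrees at almost all places with an isobaric sum of representations $\Pi|\det|^s$, with $\Pi$ unitary cuspidal and $s$ real, $|s|\leq\frac{k-1}2$.
\end{itemize}
\end{definition}

\begin{lemma}\label{L:criterion}
Let $\pi$ be $k$-admissible on $\U(V)$, and let $\dim V'=\dim V+k$. Assume that Lemma \ref{L:real} applies with definite excess at every real place, and that $\vartheta(\pi_v)\neq0$ at every finite place. Then $\vartheta(\pi)$ is non-zero and $k$-admissible, and its lift to $\U(V)$ through $\bar\omega$ is $\pi$.
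\end{lemma}

\begin{proof}
The lower lifts vanish at the real places, so $\vartheta(\pi)$ is cuspidal. By the Rallis inner product formula (\cite[\S11]{GQT}, and \cite{Li2} in the convergent range), it is non-zero under two conditions: the standard $L$-function $L(s,\pi^\vee\times\chi^{-1})$ does not vanish at $s=\frac{k+1}2$, and the normalized local doubling integrals do not vanish on Siegel--Weil sections. The second condition is equivalent to $\vartheta(\pi_v)\neq0$, by \cite[Proposition 11.5]{GQT} at finite places and by \cite[Proposition 1.2]{Ic} at real places. For the first, the partial $L$-value is a product of values of unitary cuspidal $L$-functions at real points $\geq1$. These do not vanish \cite{JS}, and local factors have no zeros.

Wu \cite{Wu} proved that a non-zero cuspidal lift is irreducible and that its lift through $\bar\omega$ is the original representation. The unramified correspondence twists the base change of $\pi^\vee$ by a unitary character and adjoins the characters $\chi'|\cdot|^s$, $s\in\rho_k$.

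It remains to check multiplicity one. Let $\pi^*$ be cuspidal and isomorphic to $\vartheta(\pi)$. For lifts to spaces of dimension at most $\dim V'$, Yamana \cite[Theorem 10.1]{Ya} characterizes the first non-zero lift in a Witt tower by the standard $L$-function and the local lifts. These depend only on the isomorphism class. Hence $\pi^*$, like $\vartheta(\pi)$, first occurs at $V$. Its lift there is cuspidal and isomorphic to $\pi$, so equals $\pi$. Wu's theorem now gives $\pi^*=\vartheta(\pi)$.
\end{proof}

\begin{lemma}\label{L:existence}
Let $k\in\{1,2\}$, let $(\pi_i)$ be a finite family of cuspidal representations of $\U(V)$, and let $x_v\in\frac{\dim V+k}2+\Z$ for each real $v$. There is a character $\chi$ with exponents $x_v$ and the following property. For any choice of signatures, there is a space $V'$ of dimension $\dim V+k$ with these signatures such that $\vartheta(\pi_{i,v})\neq0$ for all $i$ and all finite $v$.
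\end{lemma}

\begin{proof}
At split places the lift is always non-zero \cite{Mi}. Let $v$ be finite and non-split. Call $\chi_v$ exceptional if some $\pi_{i,v}$ lifts to a space of dimension less than $\dim V$. By Kudla's theorem on supercuspidal supports \cite[Chapitre 3]{MVW}, there are then two possibilities. Either an unramified twist of $\chi_v^{\pm1}$ occurs in the supercuspidal support of $\pi_{i,v}$, or the unitary factor of that support itself lifts to a smaller dimension. In the second case its parameter involves $\chi_v^{\pm1}$ \cite[Theorem 4.1]{AG}. So there are finitely many exceptional characters, and they are unramified if $V_v$ and all $\pi_{i,v}$ are.

The first occurrence dimensions in the two Witt towers add up to $2\dim V+2$ \cite{SZ2}. If $\chi_v$ is not exceptional, both are at least $\dim V$, so both are at most $\dim V+k$. Both spaces $V'_v$ then give non-zero lifts.

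Let $S$ be a non-empty finite set of non-split finite places. We require it to contain each such place that divides $2$ or where $K$, $\psi$, $\delta$, $V$ or some $\pi_i$ is ramified. The compact group $\prod_{v\in S\cup\infty}\U(1)(F_v)$ embeds in $[\U(1)]$. Hence there is a $\chi$ with exponents $x_v$ that is not exceptional at any $v\in S$. Let $v\notin S$ be non-split, and take $V'_v$ to have a self-dual lattice. Either $\chi_v$ is ramified, hence not exceptional, or all data are unramified. In both cases the lifts are non-zero. Finally, choose the spaces at $S$ so that the product formula for the discriminant holds.
\end{proof}

\section{Periods under theta lifting}\label{S:periods}

The goal of this section is Proposition \ref{P:invariance}. Bessel and Fourier--Jacobi periods alternate in our argument, so we treat them together.

\subsection{Data and arrays}

Let $d\geq0$ and $r=\lfloor d/2\rfloor$. A \emph{datum} $\cD$ of corank $d$ consists of the following.
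\begin{itemize}
\item A hermitian space $W$, a hermitian line $Ke$, and $V=X\oplus V_0\oplus Y$ with bases $x_l,y_l$ ($1\leq l\leq r$) as above. Here $V_0=W\oplus Ke$ if $d$ is odd, and $V_0=W$ if $d$ is even.
\item A character $\xi(u)=\psi(\Tr\sum_{l<r}c_lb_l)$, with $c_l\in K^\times$, of the maximal unipotent subgroup $U_r\subset\GL(X)$ whose elements satisfy $uy_l=y_l+b_ly_{l+1}+\cdots$.
\item A representation $\nu$ of $H(\A)$, where $N=N_X\rtimes U_r$ and $H=N\rtimes\U(W)$, in which $U_r$ acts by $\xi$. If $d$ is odd, $\nu$ is a character, trivial on $\U(W)$ and equal to $\psi(\Tr(c_r\<v_r,e\>))$ on $N_X$, with $c_r\in K^\times$. If $d$ is even, $\nu$ is $\omega_{W,Ke}$, with a splitting character $\mu$ over $\U(W)$, and $N_X$ acts by $\nu_{y_r\otimes e}$.
\end{itemize}
Let $\Theta_\nu$ be the identity of $\C$ for odd $d$, and the theta functional for even $d$. For automorphic forms $f$ on $\U(V)$ and $f_0$ on $\U(W)$, one of them cuspidal, and for $\phi\in\nu$, the period is
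\[
\cP(f\otimes f_0\otimes\phi)=\int_{[H]}f(h)f_0(h)\,\Theta_\nu(\nu(h)\phi)\,dh.
\]

An \emph{array} $\fa$ on $\cD$ consists of finite families $(\pi_i)$ and $(\sigma_j)$ of irreducible cuspidal representations of $\U(V)$ and $\U(W)$. We require $\pi_i\cong\pi_\infty\otimes\pi_{i,f}$ and $\sigma_j\cong\sigma_\infty\otimes\sigma_{j,f}$ for fixed discrete series representations $\pi_\infty,\sigma_\infty$. By archimedean multiplicity one \cite{SZ1,JSZ,LS}, the period on $\pi_i\otimes\sigma_j\otimes\nu$ is $\ell_\infty\otimes\cP_{ij}$, with $\ell_\infty$ independent of $(i,j)$. We take $\cP_{ij}=0$ if the period vanishes. Other choices multiply $\cP_{ij}$ by a scalar depending on $i$ and a scalar depending on $j$.

The \emph{configuration} of $\fa$ at a real place $v$ is the pair of sets
\[
\ic(\pi_v),\qquad-\ic(\sigma_v)-m_v,
\]
taken up to a common isometry of $\R$. Here $m_v$ is the exponent of $\mu_v$ for even $d$, and $m_v=0$ for odd $d$. Elements of the two sets differ by elements of $\frac12+\Z$. If $d=0$ we may interchange the two families, and this interchanges the two sets.

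\subsection{Linked data}

Let $\cD$ have corank $d\geq1$, and let $\omega=\omega_{V,V'}$. Let $\Omega\subset V'^r$ be the set of linearly independent tuples whose Gram matrix is $0$ if $d$ is odd, and ${\rm diag}(0,\dots,0,-\<e,e\>)$ if $d$ is even. By Witt's theorem, $\Omega$ is empty or a single $\U(V')(F)$-orbit. Given $z^0\in\Omega$, we construct a datum $\cD'$ of corank $d-1$ on $V'$ and a surjection
\[
\Lambda:\omega\otimes\nu\longrightarrow\omega_{W,W'}\otimes\nu'.
\]
Put $r'=\lfloor\frac{d-1}2\rfloor$ and $x'_l=z^0_l$ for $l\leq r'$. Choose a decomposition $V'=X'\oplus V_0'\oplus Y'$, with $z_r^0\in V_0'$ if $d$ is even. Using the mixed model twice, view $\varphi\in\omega$ as a function on $(Y\otimes V')\oplus(V_0\otimes Y')$ with values in $\omega_{V_0,V_0'}$.
\begin{itemize}
\item Let $d$ be odd, and put $W'=V_0'$. The values lie in $\omega_{W,W'}\otimes\omega_{Ke,W'}$. The group $N_X$ acts on the value at $z^0+\sum w_l\otimes y'_l$ by $\psi(\pm\Tr(\delta\sum\<v_l,w_l\>))$. This character is $\nu^{-1}$ at exactly one such point, $p=z^0+e'\otimes y_r'$, where $e'\in K^\times e$. (For $r=0$ take $p=0$ and $e'=e$.) Put $\Lambda(\varphi\otimes1)=\varphi(p)$.
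\item Let $d$ be even. Put $e'=z^0_r$ and $V_0'=W'\oplus Ke'$. The values lie in $\omega_{W,W'}\otimes\omega_{W,Ke'}$. Give the second factor the splitting character $\mu^{-1}$, so that it is dual to $\nu$. Put $p=z^0$, and let $\Lambda(\varphi\otimes\phi)$ be the contraction of $\varphi(p)$ with $\phi$.
\end{itemize}

Let $Q\subset\U(V')$ be the stabilizer of $z^0$. For $n'\in N'$ there is a unique $u(n')\in U_r$ such that $(u(n'),n')$ fixes $z^0$. This defines a surjective homomorphism $N'\to U_r$ with kernel $N'\cap Q$, and $Q=(N'\cap Q)\rtimes\U(W')$. Up to sign and conjugation, the coordinates $b_l$ of $u(n')$ are the coordinates $b_l'$ of $n'$, together with $\<v'_{r'},e'\>$ if $d$ is even. By \eqref{E:mixed}, there is therefore a unique choice of the constants $c_l'\in K^\times$ for which
\begin{equation}\label{E:Lambda}
\Lambda\big(\omega(u(n')h,n'h')\varphi\otimes\nu(u(n')h)\phi\big)=\big(\omega_{W,W'}(h,h')\otimes\nu'(n'h')\big)\Lambda(\varphi\otimes\phi)
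\end{equation}
for $h\in\U(W)$, $h'\in\U(W')$ and $n'\in N'$. This defines $\cD'$, and we say that $\cD$ is \emph{linked to} $\cD'$.

The construction can be reversed. Given $\cD'$, a space $W$ and a Weil representation $\omega_{W,W'}$, take $Ke=Ke'$ if $d$ is odd and $Ke=-Ke'$ if $d$ is even. The constants $c_l$ are then read off from $p$ and \eqref{E:Lambda}, and we obtain a datum $\cD$ linked to $\cD'$.

The following is an instance of the transfer of periods studied in \cite{Fu,GZ,Wang}. We prove it in the exact form that we need.

\begin{prop}\label{P:unfold}
Let $f'$ and $f_0$ be cusp forms on $\U(V')$ and $\U(W)$. Then $\cP(\vartheta(\varphi,f')\otimes f_0\otimes\phi)$ vanishes if $\Omega$ is empty. Otherwise it equals the absolutely convergent integral
\begin{equation}\label{E:unfold}
\int_{Q(\A)\backslash\U(V')(\A)}\cP'\Big(gf'\otimes\big(\vartheta(\,\cdot\,,f_0)\otimes1\big)\Lambda(\omega(g)\varphi\otimes\phi)\Big)\,dg.
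\end{equation}
\end{prop}

\begin{proof}
Write $\Theta(\varphi)=\sum_{z\in V'^r}\Theta(\varphi(z))$. The sum of absolute values has moderate growth on $[\U(W)]\times[\U(V')]$, while $f'$ and $f_0$ decrease rapidly and $[N]$ is compact. This justifies the rearrangements below.

First integrate the term indexed by $z$ over $[N_X]$ against $\Theta_\nu$. The subgroup of hermitian matrices forces the prescribed Gram matrix. Moreover, the term vanishes if $z_r=\sum_{l<r}a_lz_l$. For even $d$, this follows from the Gram matrix. For odd $d$, the elements with $v_l=-a_lv_r$ ($l<r$) act trivially through $\nu_z$, but not through $\nu$.

Next suppose that $z_l$ lies in the span of $z_1,\dots,z_{l-1}$ for some $l<r$. The $U_r(F)$-orbit of $z$ then contains a tuple with $z_l=0$. The stabilizer of this tuple contains the root subgroup $y_l\mapsto y_l+by_{l+1}$, on which $\xi$ is non-trivial. So the integral over $[U_r]$ kills the orbit. Only $z\in\Omega$ remain.

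For $z=z^0$, the integral over $[N_X]$ is $(\Theta\otimes\Theta_{\nu'})\circ\Lambda$. This is the orthogonality of characters, combined for even $d$ with Parseval's identity for theta functions in the variable $v_r$. Put
\[
I(\varphi\otimes\phi)=\int_{[\U(W)]}f_0(h)\,(\Theta\otimes\Theta_{\nu'})\big(\Lambda(\omega(h)\varphi\otimes\nu(h)\phi)\big)\,dh.
\]
Unfolding the sum over $\Omega$, we find that the period is
\[
\int_{[U_r]}\int_{Q(\A)\backslash\U(V')(\A)}\int_{[Q]}f'(qg)\,I\big(\omega(u,qg)\varphi\otimes\nu(u)\phi\big)\,dq\,dg\,du.
\]
Write $u=u(n')$ and replace $g$ by $n'g$; note that $n'$ normalizes $Q$. The integrals over $[Q]$ and $[U_r]$ combine into one over $[H']$, and \eqref{E:Lambda} gives \eqref{E:unfold}.
\end{proof}

Let $f'\in\pi'$ and $f_0\in\sigma$, where $\pi'$, $\sigma$ and $\sigma'=\vartheta(\sigma)$ are irreducible and cuspidal. Let $b:\omega_{W,W',f}\otimes\sigma_f\to\sigma'_f$ be the finite part of the theta map. For an $H'(\A_f)$-invariant functional $\ell'$ on $\pi_f'\otimes\sigma_f'\otimes\nu_f'$, put
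\begin{equation}\label{E:T}
T(\ell')(\varphi\otimes x'\otimes y\otimes\phi)=\int_{Q(\A_f)\backslash\U(V')(\A_f)}\ell'\Big(gx'\otimes\big(b(\,\cdot\,\otimes y)\otimes1\big)\Lambda(\omega(g)\varphi\otimes\phi)\Big)\,dg,
\end{equation}
where the measure is $\Q$-valued.

\begin{lemma}\label{L:T}
The integrand in \eqref{E:T} has compact support, and $T$ is injective. If $\cP'$ is non-zero on $\pi'\otimes\sigma'\otimes\nu'$, then \eqref{E:unfold} is not identically zero.
\end{lemma}

\begin{proof}
Write $g=n'ag_0k$, with $n'\in N'$, $a={\rm diag}(a_1,\dots,a_{r'})\in\GL(X')$, $g_0\in\U(V_0')$ and $k$ in a fixed compact set. On the support, $g^{-1}z^0$ is bounded, that is, confined to a compact subset of $V'(\A_f)^r$. Looking at the coefficient of $x_l'$ in $kg^{-1}x'_l$, we see that each $a_l^{-1}$ is bounded.

The vectors $kx'$ are fixed by a common open subgroup, and the simple root subgroups of $U_{r'}$ act on $\nu'$ by non-trivial characters. Invariance of $\ell'$ therefore bounds each $a_l/a_{l+1}$. If $d$ is odd, the same argument for the hermitian matrices in $N_{X'}$ bounds $\Nm(a_{r'})$. If $d$ is even, the argument for $N_{X'}$ bounds the vector $a_{r'}g_0^{-1}e'$, hence its length, and so again $\Nm(a_{r'})$. Thus all $a_l^{\pm1}$ are bounded, and $a$ lies in a compact set. The boundedness of $g^{-1}z^0$ now confines $u(n')$, and for even $d$ also $g_0^{-1}e'$, to compact sets. So the support is compact modulo $Q(\A_f)$.

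If $\ell'\neq0$, choose data for which the integrand is non-zero at $g=1$. Multiply $\varphi$ by the characteristic function of a small compact open neighbourhood of $z^0$ in the variable $z$. The map $g\mapsto g^{-1}z^0$ is a homeomorphism from the compact support onto its image, so the integral becomes a non-zero multiple of the value at $1$. At the archimedean places the orbit of $z^0$ is a locally closed submanifold, and a bump function has the same effect.
\end{proof}

Let $\cD$ be linked to $\cD'$. We say that an array $\fa$ on $\cD$ is \emph{linked to} an array $\fa'$ on $\cD'$ if
\[
\pi_i=\vartheta(\pi'_i)\text{ through }\omega_{V,V'},\qquad\sigma_j'=\vartheta(\sigma_j)\text{ through }\omega_{W,W'}.
\]
By Howe duality, we can factor the theta maps so that their archimedean parts do not depend on $i$ or $j$. Let $a_i:\omega_f\otimes\pi'_{i,f}\to\pi_{i,f}$ and $b_j$ be their finite parts, and let $T_j$ be the map \eqref{E:T} for $b_j$. The archimedean factors of both sides of Proposition \ref{P:unfold} are independent of $(i,j)$. With Lemma \ref{L:T}, this gives
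\begin{equation}\label{E:link}
\cP_{ij}\circ a_i=C\cdot T_j(\cP'_{ij}),\qquad C\in\C^\times\text{ independent of }(i,j).
\end{equation}

We also record how configurations change. We have $\dim W'-\dim W=\dim V'-\dim V+1$. The splitting characters of $\omega_{W,W'}$ are $(\chi,\chi'\mu'^{-1})$ for odd $d$ and $(\chi\mu,\chi')$ for even $d$. Suppose that $\dim V'=\dim V+k$, that $\chi_v,\chi'_v$ have exponents $x,x'$, and that Lemma \ref{L:real} applies. If $\fa$ has configuration $(\sA,\sB)$, then that of $\fa'$ is the image of
\begin{equation}\label{E:config}
\big(\sA\cup(x+\rho_k),\ \sB\cup(x+\rho_{k+1})\big)
\end{equation}
under $y\mapsto x-x'-y$. If instead $\dim W=\dim W'+k$, the same computation applies with the roles of the arrays reversed. The configuration of $\fa$ then arises from that of $\fa'$ by adjoining concentric translates of $\rho_{k+1}$ to the first set and of $\rho_k$ to the second.

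\subsection{Galois equivariance}

Keep $\tau$ and $\zeta$ as in \S\ref{SS:conj}. Let $\cD^\tau$ be obtained from $\cD$ by replacing $\psi,\mu$ by $\psi^\tau,\mu^\tau$. Let $t\in\GL(X)(\A_f)$ be the diagonal element with
\[
ty_l=\begin{cases}\Nm(\zeta)^{r+1-l}\,y_l&\text{if $d$ is odd},\\ \zeta\,\Nm(\zeta)^{r-l}\,y_l&\text{if $d$ is even}.\end{cases}
\]
Let $R:\nu_f\to\nu_f^\tau$ be $\tau$ for odd $d$, and the map $J$ for even $d$. The conjugation $h\mapsto t^{-1}ht$ multiplies each $b_l$ by $\Nm(\zeta)$. It multiplies $v_r$ by $\Nm(\zeta)$ or $\zeta$ according to the parity of $d$. Hence
\[
R\,\nu(h)=\nu^\tau(t^{-1}ht)\,R,\qquad h\in H(\A_f).
\]

A \emph{conjugate} of $\fa$ is an array $\fa^\tau$ on $\cD^\tau$ with the same archimedean components and with finite parts ${}^\tau\pi_{i,f}$, ${}^\tau\sigma_{j,f}$. Given $\tau$-linear isomorphisms $\alpha_i:\pi_{i,f}\to{}^\tau\pi_{i,f}$ and $\beta_j:\sigma_{j,f}\to{}^\tau\sigma_{j,f}$, define invariant functionals $\cP_{ij}^\sharp$ by
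\[
\cP^\sharp_{ij}(t^{-1}\alpha_ix\otimes\beta_jy\otimes R\phi)=\tau\big(\cP_{ij}(x\otimes y\otimes\phi)\big).
\]
We call $(\fa,\fa^\tau)$ \emph{equivariant} if $\alpha_i,\beta_j$ can be chosen so that $\cP_{ij}^\sharp=\cP_{ij}^\tau$ for all $(i,j)$.

\begin{prop}\label{P:invariance}
Suppose that $\fa$ is linked to $\fa'$ through $\omega$, and that conjugates $\fa^\tau$ and $\fa'^\tau$ are linked through $\omega^\tau$ and the same point $p$. Then $(\fa,\fa^\tau)$ is equivariant if and only if $(\fa',\fa'^\tau)$ is.
\end{prop}

\begin{proof}
By Howe duality, the relations
\[
a_i^\tau(J\varphi\otimes\alpha_i'x')=\alpha_i\,a_i(\varphi\otimes x'),\qquad b_j^\tau(J\varphi_0\otimes\beta_jy)=\beta_j'\,b_j(\varphi_0\otimes y)
\]
give bijections between the choices of $\alpha_i$ and $\alpha_i'$, and between those of $\beta_j$ and $\beta_j'$. Fix corresponding choices.

If $t'$ multiplies $y'_l$ by $s$, then it multiplies $x_l'$ by $\bar s^{-1}$. The definitions of $t$ and $t'$ thus show that $(t,t')$ multiplies each summand $y_l\otimes x'_l$ of $p$ by $\zeta$. The same holds for the last summand, $e'\otimes y_r'$ or $y_r\otimes e'$. So $(t,t')p=\zeta p$. By \eqref{E:mixed} and Lemma \ref{L:J},
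\[
\Lambda^\tau\big(\omega^\tau(t,t')^{-1}J\varphi\otimes R\phi\big)=C_1\cdot(J\otimes R')\Lambda(\varphi\otimes\phi)
\]
with $C_1\in\C^\times$. For even $d$ we also use that a Heisenberg-invariant pairing is unique up to a scalar.

Since \eqref{E:T} is a finite sum with rational coefficients, we may apply $\tau$ term by term. The element $t'$ normalizes $Q$, and the substitution $g\mapsto t'^{-1}gt'$ gives
\[
T_j^\tau(\cP'^\sharp_{ij})\big(\omega^\tau(t,t')^{-1}J\varphi\otimes t'^{-1}\alpha_i'x'\otimes\beta_jy\otimes R\phi\big)=C_2\cdot\tau\big(T_j(\cP'_{ij})(\varphi\otimes x'\otimes y\otimes\phi)\big).
\]
Also $a_i^\tau(\omega^\tau(t,t')^{-1}J\varphi\otimes t'^{-1}\alpha_i'x')=t^{-1}\alpha_ia_i(\varphi\otimes x')$. Applying \eqref{E:link} to both linked pairs, we obtain
\[
\cP^\sharp_{ij}\circ a_i^\tau=C_3\cdot T_j^\tau(\cP'^\sharp_{ij}),\qquad\cP^\tau_{ij}\circ a_i^\tau=C_4\cdot T^\tau_j(\cP'^\tau_{ij}).
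\]
All the constants are non-zero and independent of $(i,j)$, so they can be absorbed into the $\alpha_i$ or the $\alpha_i'$. The assertion follows, because $a_i^\tau$ is surjective and $T_j^\tau$ is injective.
\end{proof}

\section{Proof of the main results}\label{S:main}

We first prove Theorem \ref{T:B}, and then combine it with the Ichino--Ikeda formula.

\subsection{Reduction to definite groups}

Call an array \emph{full} if no row and no column of $(\cP_{ij})$ is zero.

\begin{lemma}\label{L:move}
Let $k\in\{1,2\}$, and let $\fa$ be a full array with a conjugate $\fa^\tau$. Designate either of the two families as the first. Assume that in both arrays the first family is $k$-admissible and the second is $(k+1)$-admissible. At each real $v$, let $\sA_v$ and $\sB_v$ be the sets of the configuration belonging to the first and second family. Let $x_v+\rho_k\subset\sA_v+\Z$ be disjoint from $\sA_v$, with $x_v+\rho_{k+1}$ disjoint from $\sB_v$.

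Then there is a full array $\fa_+$ with configurations $(\sA_v\cup(x_v+\rho_k),\ \sB_v\cup(x_v+\rho_{k+1}))$, and a conjugate $\fa_+^\tau$, with the same admissibility properties. The pair $(\fa,\fa^\tau)$ is equivariant if and only if $(\fa_+,\fa_+^\tau)$ is.
\end{lemma}

\begin{proof}
Lift the first family, through the complex conjugate of a Weil representation, to a space whose dimension is larger by $k$. Choose the splitting character by Lemma \ref{L:existence}, with the exponents that put the new block at $x_v$. At each real place choose one of the two definite excesses. For every such choice, Lemmas \ref{L:existence} and \ref{L:criterion} give a space on which the lifts are non-zero and $k$-admissible, and lift back to the first family. There are two cases.

\emph{Case 1: the first family is $(\pi_i)$ and $d\geq1$.} We have written $\pi_i=\vartheta(\pi_i')$. Since $\fa$ is full, Proposition \ref{P:unfold} shows that $\Omega\neq\emptyset$, so that $\cD'$ is defined. It also shows that $\vartheta(\sigma_j)\neq0$ on $\U(W')$ for every $j$.

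\emph{Case 2: the first family lives on the smaller space.} By interchanging the families, we include here the case of corank $0$. Denote the given datum and families by $\cD'$, $\pi_i'$, $\sigma_j'$. We have written $\sigma_j'=\vartheta(\sigma_j)$ with $\sigma_j$ on a space $W$. Form the datum $\cD$ linked to $\cD'$. Since the array is full, Proposition \ref{P:unfold} and Lemma \ref{L:T} show that $\vartheta(\pi_i')\neq0$ on $\U(V)$ for every $i$.

In both cases, every member of the second family has a non-zero lift to a space whose dimension is larger by $k+1$. Hence all its local lifts are non-zero. By Lemma \ref{L:real}, its excess $(p,q)$ at a real place $v$ satisfies $p,q\geq0$ and $p+q=k+1$. This holds for both choices of excess for the first family at $v$. The two resulting pairs $(p,q)$ differ by $(k,-k)$, because the orthogonal complement of the smaller new space in the larger one is fixed. So one of the two pairs is $(k+1,0)$ or $(0,k+1)$. Make that choice at every $v$.

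By Lemma \ref{L:criterion}, the lifts of the second family are now $(k+1)$-admissible. We obtain an array $\fa_+$, and one of $\fa$, $\fa_+$ is linked to the other. It is full by \eqref{E:link} and Lemma \ref{L:T}, and its configuration is given by \eqref{E:config}.

Define $\fa_+^\tau$ by lifting $\fa^\tau$ to the same spaces through the $\tau$-conjugate Weil representations. By Lemma \ref{L:J}, the local lifts at finite places are the $\tau$-conjugates of the previous ones. At real places they are unchanged. Lemma \ref{L:criterion} shows that $\fa_+^\tau$ is a conjugate of $\fa_+$ with the required admissibility, and that it is linked with $\fa^\tau$ in the same way. Now apply Proposition \ref{P:invariance}.
\end{proof}

\begin{lemma}\label{L:definite}
Let $\fa$ be a full array of corank $1$ such that the two sets of its configuration interlace at every real place. Let $\fa^\tau$ be a conjugate whose members have multiplicity one. Then $(\fa,\fa^\tau)$ is equivariant.
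\end{lemma}

\begin{proof}
Let $v$ be real. The representation $\pi_v\otimes\sigma_v$ has a non-zero $\U(W_v)$-invariant functional. By the classical branching law, so does the representation with the same infinitesimal character of the pair of compact groups with the same line $K_ve$. Only one member of a tempered Vogan packet has this property \cite{BP}. So $V$ is totally definite.

The contragredient of $\pi_\infty$ is then an algebraic representation $M$ of ${\rm Res}_{F/\Q}\U(V)$ defined over $\Kg$. Each $\pi_{i,f}$ is a subspace of
\[
\{f:\U(V)(\A_f)\to M_\C\ \text{smooth}\mid f(\gamma g)=\gamma f(g)\text{ for }\gamma\in\U(V)(F)\}.
\]
The same holds for $\sigma_{j,f}$, with a representation $M_0$. Let $\alpha_i$ and $\beta_j$ be given by $f\mapsto\tau\circ f$. By multiplicity one, their images are the members of $\fa^\tau$. For both arrays, the finite part of the period can be taken to be
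\[
f\otimes f_0\longmapsto\int_{\U(W)(F)\backslash\U(W)(\A_f)}\ell(f(h)\otimes f_0(h))\,dh,
\]
where $\ell$ is a $\Kg$-rational invariant functional on $M\otimes M_0$. This is a finite sum with rational coefficients, so it commutes with $\tau$.
\end{proof}

\subsection{Bessel periods}\label{SS:Bessel}

From now on $\cD$ has odd corank $n-m=2r+1$, with $\dim W=m$. Let $\Pi$ be a regular algebraic conjugate self-dual cuspidal representation of $\GL_n(\A_K)$. By \cite{Mok,KMSW,CZ}, the discrete automorphic representations of $\U(V)$ with base change $\Pi$ are exactly the members of the adelic $L$-packet of $\Pi$, and each has multiplicity one. They are cuspidal, tempered \cite{Ca}, and discrete series at the real places. In particular they are $1$-admissible.

Let $\pi$ be one of them, and let $\tau\in\Aut(\C/\Kg)$. We claim that $\pi_\infty\otimes{}^\tau\pi_f$ is automorphic, with base change ${}^\tau\Pi$. Indeed, $\pi_f$ occurs in the interior cohomology of $\U(V)$ with coefficients defined over $\Kg$. Hence so does ${}^\tau\pi_f$, which is therefore the finite part of a discrete automorphic representation (cf.\ \cite[\S3.5]{Cl}). Unramified base change commutes with $\tau$. By \cite[Th\'eor\`eme 3.13]{Cl}, ${}^\tau\Pi$ is cuspidal, and it has the same infinity type as $\Pi$. The claim follows from the description above.

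Let $t_\tau\in\GL(X)(\A_f)$ multiply $y_l$ by $\kappa_\tau^{r+1-l}$, so that $\tau(\nu(h))=\nu(t_\tau^{-1}ht_\tau)$ on $H(\A_f)$. In the next theorem, both $\cP_{ij}$ and $\cP_{ij}^\tau$ are taken with respect to $\cD$.

\begin{thm}\label{T:periods}
Let $(\pi_i),(\sigma_j)$ be an array on $\cD$ whose members have cuspidal regular algebraic base changes satisfying \eqref{E:reg}. For every $\tau\in\Aut(\C/\Kg)$ there are $\tau$-linear isomorphisms $\alpha_i,\beta_j$ such that
\[
\tau\big(\cP_{ij}(x\otimes y)\big)=\cP^\tau_{ij}\big(t_\tau^{-1}\alpha_ix\otimes\beta_jy\big)\quad\text{for all }i,j.
\]
\end{thm}

\begin{proof}
The element $t_\tau t^{-1}$ is the finite part of the rational element $y_l\mapsto a_\tau^{r+1-l}y_l$, which carries $\nu$ to $\nu^\tau$. Translation by it identifies the periods for $\cD$ and $\cD^\tau$. So we must show that $(\fa,\fa^\tau)$ is equivariant.

Assume first that $\fa$ is full. Rename the sets of the configuration, if necessary, so that $(g_\sA,g_\sB)=(2,3)$. Record the order of $\sA_v\cup\sB_v$ as a word in the letters $a$ and $b$. We use two kinds of blocks, with consecutive entries $\frac12$ apart:
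\[
bab:\ (x+\rho_1,\ x+\rho_2),\qquad ababa:\ (x+\rho_3,\ x+\rho_2).
\]
By \eqref{E:reg}, a block $bab$ fits between any two neighbouring $a$'s, and a block $ababa$ fits between any two neighbouring $b$'s. Insert these blocks. Then append $bab$ at each end where the word ends in $a$. The word now alternates, and begins and ends with $b$. If $M_1$ blocks of the first kind and $M_2$ of the second were used, then $M_1-M_2=|\sA_v|-|\sB_v|+1$. Appending $ababa$ and then $bab$ raises both numbers by one. So we may take $M_1$ and $M_2$ independent of $v$.

Apply Lemma \ref{L:move} $M_1$ times with $k=1$, taking the family attached to $\sA$ as the first. This inserts the blocks $bab$. That family remains $1$-admissible, and the other is $2$-admissible. Next apply the lemma $M_2$ times with $k=2$, taking the family attached to $\sB$ as the first. This inserts the blocks $ababa$. The final array has corank $1$ and interlacing configurations. It is equivariant by Lemma \ref{L:definite}, and hence so is the original one.

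In particular, the theorem holds for a single pair with non-zero period. Applying this to $\tau$ and to $\tau^{-1}$, we see that $\cP_{ij}=0$ if and only if $\cP_{ij}^\tau=0$. The general case follows by deleting the zero rows and columns.
\end{proof}

\subsection{Local constants}

Take $\<e,e\>=1$ and all $c_l=1$. Let $\mathsf c$ be the conjugate-linear involution of $V$ that fixes $e$ and an orthogonal basis of $W$, and multiplies $x_l$ and $y_l$ by $(-1)^{r+1-l}$. The involution $\iota(g)=\mathsf cg\mathsf c$ of $\U(V)$ preserves $\U(W)$ and $N$, and inverts $\nu$. It carries irreducible representations to their contragredients. This is \cite[Chapitre 4]{MVW} at finite places, and is clear for discrete series at real places.

Let $v$ be a finite place at which $(\Pi_1,\Pi_2;\Sigma_1,\Sigma_2)$ is coherent, with associated representations $\pi_{i,v}$ and $\sigma_{j,v}$. Assume that these are fixed up to isomorphism by $\Aut(\C/E)$; we verify this in the proof of Theorem \ref{T:main}. The spaces
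\[
\cH_{ij}=\Hom_{H(F_v)}(\pi_{i,v}\otimes\sigma_{j,v}\otimes\nu_v,\C)
\]
are one-dimensional. Consider the line
\[
\cL_v=\cH_{11}\otimes\cH_{22}\otimes\cH_{12}^{-1}\otimes\cH_{21}^{-1}.
\]
Non-zero elements $\ell_{ij}\in\cH_{ij}$ define $\CR(\ell_{ij})\in\cL_v$. Scalars depending only on $i$ or only on $j$ cancel, so $\cL_v$ does not depend on the realizations of the representations. It carries two further structures.

First, for $\tau\in\Aut(\C/E)$, choose $\tau$-linear automorphisms $\alpha_i$ of $\pi_{i,v}$ and $\beta_j$ of $\sigma_{j,v}$. For $\ell\in\cH_{ij}$, define $\ell^\sharp\in\cH_{ij}$ by
\[
\ell^\sharp(t_{\tau,v}^{-1}\alpha_ix\otimes\beta_jy)=\tau(\ell(x\otimes y)).
\]
The induced map on $\cL_v$ does not depend on the choices, and we get a semilinear action of $\Aut(\C/E)$. The representations have models over a finite extension $E'$ of $E$. Normalize $\ell_{ij}$ to be $1$ on some $E'$-rational vector $x\otimes y$. Then $\CR(\ell_{ij})$ is fixed by every $\tau$ that fixes $E'$ and for which $t_{\tau,v}$ fixes these vectors $x$. These include all $\tau$ that fix a suitable number field. By Hilbert's Theorem 90, the invariants in $\cL_v$ form an $E$-line $Ee_v$.

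Second, let $I_v^\natural$ be the normalized local Bessel integral of \cite{Liu} and \cite[\S1.3]{BPC}. It is the regularized integral over $H(F_v)$ of a matrix coefficient against $\nu_v$, divided by $L(\frac12,\Pi_{i,v}\times\Sigma_{j,v})$ and by factors depending only on $i$ or only on $j$. It is non-zero because $\cH_{ij}\neq0$ \cite{BP}. Choose isomorphisms from $\pi_{i,v}$ and $\sigma_{j,v}$ to their contragredients that are compatible with $\iota$, and denote them also by $\iota$. Then
\[
q_{ij,v}(x,x')=I_v^\natural(x,\iota x')
\]
is an element of $\cH_{ij}^{\otimes2}$. The element $q_v=\CR(q_{ij,v})\in\cL_v^{\otimes2}$ is independent of the choices. It is also independent of $\mathsf c|_{W_v}$, since two choices differ by an element of $\U(W_v)$.

\begin{definition}
The local constant $c_v\in\C^\times/E^{\times2}$ is defined by $e_v^{\otimes2}=c_v\,q_v$.
\end{definition}

\begin{prop}\label{P:local}
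The constants $c_v$ have the values listed in Theorem \ref{T:A}.
\end{prop}

\begin{proof}
(2) Suppose that $\Pi_{1,v}\cong\Pi_{2,v}$; the other case is the same. Then $\pi_{1,v}\cong\pi_{2,v}$, so $\cH_{1j}=\cH_{2j}$ and $\cL_v=\C$. The element $1$ is invariant, and $q_v=1$.

(3) Take $W_v$ unramified, and a self-dual lattice adapted to the decomposition of $V_v$ and to $\nu_v$. We may assume that $\mathsf c$ preserves this lattice. By \cite[Theorem 2.2]{Liu}, $I_v^\natural$ equals $1$ on normalized spherical vectors. So the spherical representations are the distinguished ones, which proves coherence. Let $\ell_{ij}$ be $1$ on the spherical vector. Then $q_v=\CR(\ell_{ij})^{\otimes2}$. Since $t_{\tau,v}$ preserves the lattice, $\CR(\ell_{ij})$ is invariant.

(1) Identify $\U(V_v)$ with $\GL_n(F_v)$, using a basis of $W_w$ followed by multiples of $x_1,\dots,x_r,e,y_r,\dots,y_1$. For suitable multiples, $\nu_v^{-1}(n)=\psi_v(\sum_{l>m}n_{l,l+1})$. The group $H(F_v)$ lies in the mirabolic subgroup $P_n$. Realize $\pi_{i,v}=\Pi_{i,w}$ and $\sigma_{j,v}=\Sigma_{j,w}$ in their Whittaker models for $\psi_v$ and $\psi_v^{-1}$. Consider the integral of \cite{JPSS}
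\[
\int_{N_m\backslash\GL_m(F_v)}\int_{M_{r\times m}(F_v)}\Phi\begin{pmatrix}h&0&0\\x&1_r&0\\0&0&1_{r+1}\end{pmatrix}\Phi'(h)\,|\det h|^{s-(n-m)/2}\,dx\,dh,
\]
where $N_m$ is the upper unipotent subgroup. The representations are tempered, so it is holomorphic at $s=\frac12$. A change of variables shows that its value $Z_{ij}$ there lies in $\cH_{ij}$.

Every irreducible generic representation of $\GL_n(F_v)$ contains, as its unique irreducible $P_n$-submodule, the space $\cK$ of Whittaker functions with compact support on $N_n\backslash P_n$ \cite{BZ}. The restriction of $Z_{ij}$ to $\cK\otimes\sigma_{j,v}$ is non-zero and does not depend on $i$. The maps $\alpha_1,\alpha_2$ preserve $\cK$, and can be scaled to agree on it. The element $t_{\tau,v}$ lies in $P_n$ up to a scalar matrix. So $Z_{ij}^\sharp/Z_{ij}$ is a scalar depending on $i$ times a scalar depending on $j$. We may therefore take $e_v=\CR(Z_{ij})$.

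Let $Z_{ij}^\vee$ be the same functional for the contragredients and $\psi_v^{-1}$. By multiplicity one, the unnormalized Bessel integral is $k_{ij}Z_{ij}\otimes Z_{ij}^\vee$ for a scalar $k_{ij}$. Normalize the invariant pairings on $\pi_{i,v}\times\pi_{i,v}^\vee$ to agree on $\cK\times\bar\cK$. For vectors in these subspaces, the restriction of the matrix coefficient to $H(F_v)\subset P_n$ is independent of $i$. Hence $k_{ij}$ is independent of $i$.

Let $w_{n,m}={\rm diag}(1_m,w_{n-m})$, with $w_{n-m}$ the antidiagonal permutation matrix. The involutions $\iota$ and $g\mapsto w_{n,m}{}^tg^{-1}w_{n,m}$ differ by conjugation by ${\rm diag}(\gamma,\gamma')$, with $\gamma\in\GL_m(F_v)$ and $\gamma'$ diagonal. Both invert $\nu_v$, so $\gamma'$ is scalar. We may thus compute $q_v$ with the second involution. Since $n-m-1-r=r$, the local functional equation \cite[Theorem 2.7]{JPSS} reads
\[
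Z^\vee_{ij}\circ\iota=\pm\,\varepsilon(\tfrac12,\Pi_{i,w}\times\Sigma_{j,w},\psi_v)\,\frac{L(\frac12,\Pi_{i,w}^\vee\times\Sigma_{j,w}^\vee)}{L(\frac12,\Pi_{i,w}\times\Sigma_{j,w})}\,Z_{ij},
\]
with a sign depending only on $j$. The factor $L(\frac12,\Pi_{i,v}\times\Sigma_{j,v})$ is the product of the two $L$-factors in this formula. It follows that
\[
q_v=\frac{\CR\varepsilon(\frac12,\Pi_{i,w}\times\Sigma_{j,w},\psi_v)}{\big(\CR L(\frac12,\Pi_{i,w}\times\Sigma_{j,w})\big)^2}\cdot e_v^{\otimes2}.
\]
Finally we use the Galois equivariance of local factors at points of $\frac{n-m}2+\Z$, due to Chen \cite[Lemma 3.1]{Ch2}. (It is stated over $\Q_p$, and the proof is the same over $F_v$.) It says that $\tau\in\Aut(\C/E)$ fixes these $L$-factors, and multiplies the $\varepsilon$-factor by $\omega_{\Pi_{i,w}}(\kappa_\tau)^m\,\omega_{\Sigma_{j,w}}(\kappa_\tau)^n$, where $\omega_{\Pi_{i,w}}$ and $\omega_{\Sigma_{j,w}}$ are the central characters. So both cross ratios lie in $E^\times$, and (1) follows.
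\end{proof}

\subsection{Central values}

\begin{thm}\label{T:main}
Under the assumptions of Theorem \ref{T:A},
\[
\CR L(\tfrac12,\Pi_i\times\Sigma_j)\in\prod_{v\nmid\infty}c_v\cdot E^{\times2}.
\]
\end{thm}

\begin{proof}
Beuzart-Plessis and Chaudouard \cite[\S1.3]{BPC} proved that $L(\frac12,\Pi\times\Sigma)\neq0$ if and only if, for some $W$, the Bessel period is non-zero on a cuspidal representation with base change $\Pi\otimes\Sigma$. Apply this to the four pairs. The local components must be the distinguished triples. By coherence, the Hasse principle and multiplicity one, we obtain a single space $W$ and an array $(\pi_1,\pi_2;\sigma_1,\sigma_2)$ whose four periods are non-zero.

Let $\tau\in\Aut(\C/E)$. The conjugate array has the same base changes, and its periods are non-zero by Theorem \ref{T:periods}. By local uniqueness and multiplicity one, it is the original array. In particular the constants $c_v$ are defined.

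By multiplicity one again, $f\mapsto f\circ\iota$ maps $\pi_i$ onto $\bar\pi_i$ and $\sigma_j$ onto $\bar\sigma_j$. As $\iota$ inverts $\nu$, the period of $x\circ\iota$ against $\bar\nu$ equals $\cP(x)$. The Ichino--Ikeda formula for Bessel periods \cite[\S1.3]{BPC} therefore takes the form
\begin{equation}\label{E:II}
\cP(x)\cP(x')=C_iC_j'\cdot L(\tfrac12,\Pi_i\times\Sigma_j)\prod_vq_{ij,v}(x_v,x_v')
\end{equation}
for pure tensors $x,x'\in\pi_i\otimes\sigma_j$. Here $C_i$ and $C_j'$ are non-zero, and contain the Asai $L$-values at $1$ and the normalizations of the pairings.

Let $S$ be a finite set of finite places outside which all data are unramified and $c_v=1$. Fix spherical vectors outside $S$, on which $q_{ij,v}=1$. The functionals $\cP_{ij}$ then define an element
\[
\mathbf p=\CR(\cP_{ij})\in\bigotimes_{v\in S}\cL_v.
\]
The archimedean factors of \eqref{E:II} cancel in the cross ratio, so
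\[
\mathbf p^{\otimes2}=\CR L(\tfrac12,\Pi_i\times\Sigma_j)\cdot\bigotimes_{v\in S}q_v.
\]
Outside $S$, the element $t_\tau$ fixes the spherical vectors. So Theorem \ref{T:periods} says that $\mathbf p$ is fixed by $\Aut(\C/E)$. Thus $\mathbf p=y\cdot\bigotimes_{v\in S}e_v$ with $y\in E^\times$, and the cross ratio of the central values is $y^2\prod_{v\in S}c_v$.
\end{proof}

\section{Anticyclotomic twists}\label{S:twists}

A twist can be placed on either factor of a Rankin--Selberg product. This turns Theorem \ref{T:main} into a statement about a simple ratio.

\begin{corollary}\label{C:twist}
In the situation of Corollary \ref{C:A}, let $h$ be the order of $2$ modulo $q$. Then $x^{2^h-1}\in E(\mu_q)^{\times2}$.
\end{corollary}

\begin{proof}
At a non-split finite place, $\chi_v$ is trivial on $F_v^\times\mathcal O_{K_v}^\times$, which has index at most $2$. Since $q$ is odd, $\chi_v=1$. Also $\chi_\infty=1$. Put $\chi_l=\chi^{2^l}$ and
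\[
x_l=L^\natural(\Pi,\Sigma\otimes\chi_l)/L^\natural(\Pi,\Sigma).
\]
As $E\cap\Q(\mu_q)=\Q$, each $\chi_l$ is conjugate to $\chi$ under $\Aut(\C/E)$. The non-vanishing criterion of \cite{BPC} and Theorem \ref{T:periods} then give $x_l\neq0$.

Apply Theorem \ref{T:main} to the quadruple $(\Pi,\Pi\otimes\chi_l;\Sigma,\Sigma\otimes\chi_l)$ and the field $E(\mu_q)$. This quadruple is coherent, and $c_v=1$ at every non-split place. By Proposition \ref{P:local}(1),
\[
x_{l+1}/x_l^2\in E(\mu_q)^{\times2}.
\]
By induction, $x_l/x_0^{2^l}\in E(\mu_q)^{\times2}$ for all $l$. Since $x_h=x_0=x$, we get $x^{2^h-1}=y^2$ with $y\in E(\mu_q)^\times$. Thus $x$ is the square of $y\,x^{1-2^{h-1}}$.
\end{proof}

\end{document}
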